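\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dF}{\delta_{\rm F}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Denominators of Siegel--Eisenstein classes]{Denominators of Siegel--Eisenstein cohomology classes in arbitrary genus}
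\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Harder's denominator problem for the cohomology classes attached to the Siegel--Eisenstein series of genus $g$ and weight $k$. We show that their denominator in Betti cohomology is a multiple of the common denominator of the Fourier coefficients, with no prime excluded, and that the two agree at all primes $p>gk-g(g+1)/2+1$. For odd $g$ the denominator is therefore divisible by the numerator of $\zeta(1-k)\zeta(3-2k)\zeta(5-2k)\cdots\zeta(g-2k)$, and equal to it away from small primes. For even $g$ we obtain a similar formula, which also involves quadratic $L$-values.
\end{abstract}

\maketitle

\section{Introduction}

An Eisenstein series of cohomological type gives a class in the cohomology of an arithmetic group. When the class is normalized by its restriction to the boundary it is often rational, but it need not be integral. G.~Harder posed the problem of determining its denominator and predicted that the answer is governed by the $L$-values in the constant term of the series; see \cite{Ha93} and \cite{Ha}. The model case is ${\rm SL}_2(\Z)$, where the class of weight $k$ has as its denominator the numerator of $\zeta(1-k)$ (\cite{Ha}, \cite{BS}).

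In this paper we treat the holomorphic Eisenstein series $E$ of even weight $k>g+1$ for ${\rm Sp}_{2g}(\Z)$, for every $g\geq 2$. It defines a differential form of top degree
$$w=gk-g(g+1)/2$$
on a fibre power of the universal abelian variety. We let $\delta$ be the least positive constant term of an integral Betti class with the Hecke eigenvalues of $E$ (Definition \ref{denom}), and $\dF$ the least common denominator of the Fourier coefficients of $E$. Our main results, Theorems \ref{lower} and \ref{upper}, are that
$$\dF \text{ divides } \delta, \qquad\text{and}\qquad \delta/\dF \text{ has no prime factor } p>w+1.$$
If $g$ is odd it follows that $\delta$ is divisible by the numerator of
$$\cZ_g=\zeta(1-k)\prod_{i=1}^{\lfloor g/2\rfloor}\zeta(1-2k+2i),$$
and that $\ord_p\delta=\ord_p\cZ_g$ for $p>w+1$. If $g$ is even, values of quadratic Dirichlet $L$-functions also enter (see Theorem \ref{explicit} for the full statement). For example, if $k=12$ and $g$ is $2$ or $3$, then $\delta$ is $131\cdot 593\cdot 691$ times an integer with no prime factor above $31$.

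Two points are left open. At primes $p\leq w+1$ we prove only the lower bound. For even $g$ we do not exclude that a prime divides all the quadratic $L$-values in question, in which case it would occur in $\dF$ to a smaller power than in $\cZ_g$.

Let us outline the proof of the lower bound. The usual way to bound a denominator from below is to integrate the class over an integral cycle. We use instead the Fourier coefficients, and the task is to show that these behave like integral functionals on Betti cohomology. Fix a prime $p$ and an integral class $e$, and view $e$ as a class in the \'etale cohomology of the variety over $\overline\Q_p$. By a theorem of Bloch and Kato, near each point of the special fibre $e$ is congruent modulo $p^n$ to a sum of symbols $\{a_1,\dots,a_w\}$. The corresponding sums of forms
$$\frac{da_1}{a_1}\wedge\dots\wedge\frac{da_w}{a_w}$$
agree modulo $p^n$ on overlaps. As $n\to\infty$ they converge to a Siegel modular form with $p$-integral Fourier coefficients. This construction preserves constant terms and commutes with the Hecke operators away from $p$. If $e$ is an Eisenstein class with constant term $\delta$, the form must therefore be $\delta E$, up to a unit. Each Fourier coefficient of $E$ has a product of zeta values in its denominator, and we finish by choosing an index for which the local factors in the numerator are $p$-adic units. No step restricts $p$ in terms of $g$ or $k$. The opposite divisibility uses the integral crystalline comparison theorem, which is the source of the condition $p>w+1$.

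Most earlier work on Harder's problem concerns ${\rm GL}_2$. Besides \cite{Ha} and \cite{BS} we mention \cite{Mae} for totally real fields, and \cite{Br} with the references there for imaginary quadratic fields. We know of no earlier determination of $\delta$ for $g\geq2$. The number $\dF$, on the other hand, was studied by Siegel \cite{Si} and B\"ocherer \cite{Bo}, and we claim no novelty for the facts about it in Section \ref{fourier}. The passage from symbols to differential forms is that of Bloch and Kato \cite{BK}; it was applied to modular curves by Wake \cite{Wa}. Crystalline cohomology was used to study Eisenstein congruences for ${\rm GL}_2$ by Faltings and Jordan \cite{FJ}. What is new here is the use of symbols, together with their residues at a cusp, as a $q$-expansion principle for Betti cohomology. This avoids the computation of any period over an interior cycle.

\section{Notation and Definitions}

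\subsection{Basic notation}
Throughout, $g\geq 2$ and $k>g+1$ is even. We put
$$d=g(g+1)/2,\qquad s=k-g-1,\qquad w=d+gs=gk-d.$$
Let $\Gamma={\rm Sp}_{2g}(\Z)$, let $\Gamma(N)$ be its principal congruence subgroup of level $N$, and let $\mathbf H_g$ be the Siegel upper half space. We write $M_k(\Gamma(N))$ for the holomorphic modular forms of weight $k$, and $\mathbf e(x)=\exp(2\pi i x)$. The letters $p$ and $\ell$ denote primes. For each $p$ we fix an isomorphism $\C_p\cong\C$.

\subsection{The group and the Kuga variety}
Let $J=\Gamma\ltimes(\Z^{2g})^s$ be the group of automorphisms of $\mathbf H_g\times{\rm Mat}_{g\times s}(\C)$ generated by the maps
$$(Z,z)\mapsto\bigl((AZ+B)(CZ+D)^{-1},\,{}^t(CZ+D)^{-1}z\bigr),\qquad (Z,z)\mapsto(Z,z+Zm+m'),$$
for $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in\Gamma$ and integral $g\times s$ matrices $m,m'$. Let $J_N$ be the preimage of $\Gamma(N)$. For $N\geq3$ the quotient $W_N$ by $J_N$ is the $s$-fold fibre power of the universal abelian variety with level $N$ structure. It is smooth of dimension $w$, and its cohomology is that of $J_N$.

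Write $dZ\wedge dz$ for the exterior product, in a fixed order, of the $dZ_{ij}$ with $i\leq j$ and the $dz_{ia}$. The first map above has Jacobian $\det(CZ+D)^{-k}$ and the second has Jacobian $1$. So every $F\in M_k(\Gamma(N))$ defines a closed $J_N$-invariant form
$$\Omega_F=F(Z)\,dZ\wedge dz.$$

Let $\Theta\cong\Z^w$ be the subgroup of $J$ of translations $(Z,z)\mapsto(Z+B,z+m')$. We define the \emph{constant term} of a cohomology class by restriction:
$$r:H^w(J,\Z)\to H^w(\Theta,\Z)=\Z.$$
We use the same letter for other coefficients. With the appropriate orientation, $r([\Omega_F])$ is the constant Fourier coefficient of $F\in M_k(\Gamma)$.

\subsection{Hecke operators}\label{hecke}
Put $\alpha_\ell(Z,z)=(\ell Z,\ell z)$. The operator $T(\ell)$ on $H^w(J,\Z)$ is pull-back by $\alpha_\ell$, followed by the transfer from $J\cap\alpha_\ell^{-1}J\alpha_\ell$ to $J$. This subgroup is the preimage of $\Gamma_0(\ell)=\{C\equiv0\bmod \ell\}$ and has index $\prod_{i=1}^g(1+\ell^i)$. On forms we have $T(\ell)\Omega_F=\Omega_{T(\ell)F}$, where
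$$T(\ell)F(Z)=\ell^{gk-d}\sum_{\gamma\in\Gamma_0(\ell)\backslash\Gamma}\det(CZ+D)^{-k}F(\ell\,\gamma Z)$$
is the classical Hecke operator.

For $N\geq3$ let $\pi^*$ and $\pi_*$ be restriction and transfer between $J$ and $J_N$, and let $\nu=[J:J_N]=\#{\rm Sp}_{2g}(\Z/N)$. On cohomology classes and differential forms on $W_N$ we put
$$t_\ell=\pi^*\,T(\ell)\,\pi_*,\qquad\text{so that}\qquad t_\ell\,\pi^*=\nu\,\pi^*\,T(\ell).$$

\subsection{Integral models}\label{models}
Let $N\geq 3$ and $R=\Z[1/N,\mathbf e(1/N)]$. The variety $W_N$ has a smooth model $\cW$ over $R$. It classifies principally polarized abelian schemes $\mathcal A$ of dimension $g$ with a symplectic level $N$ structure and $s$ sections.

Let $\cW_\ell$ be the scheme over $R[1/\ell]$ which classifies in addition a Lagrangian subgroup $H\subset\mathcal A[\ell]$ and a symplectic level $N$ structure on $\mathcal A/H$. There are two finite \'etale maps $u,v:\cW_\ell\to\cW[1/\ell]$. The first forgets the additional data. The second takes $\mathcal A/H$, with its level structure and the images of the sections. Since $\alpha_\ell$ induces on each fibre the quotient by a Lagrangian subgroup, we have
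\begin{equation}\label{corr}
t_\ell=u_*v^*.
\end{equation}

We recall the toroidal compactification of $\cW$ and the $q$-expansion principle from \cite{FC}, Theorems IV.6.7 and VI.1.1 and \S V.1; see also \cite{La}.

\begin{prop}\label{compact}
The scheme $\cW$ is the complement of a relative normal crossings divisor $\cD$ in a smooth projective $R$-scheme $\cX$ with geometrically connected fibres, such that the following holds for $\omega=\Omega^w_{\cX/R}(\log\cD)$.

\emph{(a)} The map $F\mapsto\Omega_F$ identifies $M_k(\Gamma(N))$ with $H^0(\cX_\C,\omega)$.

\emph{(b)} There is a point $P\in\cX(R)$ along which the completed local ring is $R[[x_1,\dots,x_w]]$ and $\cD$ is given by $x_1\cdots x_w=0$. Over $\C$ the $x_i$ form a basis of the multiplicative group generated by the functions $\mathbf e(Z_{ij}/N)$ and $\mathbf e(z_{ia})$.

\emph{(c)} Put $\frac{dx}{x}=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_w}{x_w}=\pm(2\pi i)^wN^{-d}\,dZ\wedge dz$. If $R\subset R'\subset\C$ is a ring, then $F\frac{dx}{x}$ lies in $H^0(\cX_{R'},\omega)$ if and only if the Fourier coefficients of $F$ lie in $R'$. \hfill\qedsymbol
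\end{prop}

By (b), a small torus $|x_1|=\dots=|x_w|=\epsilon$ is an orbit of the real translations, and its fundamental group is $\Theta\cap J_N$. This has index $N^d$ in $\Theta$. Hence for $e\in H^w(J,\Z)$
\begin{equation}\label{torus}
\int_{|x_1|=\dots=|x_w|=\epsilon}\pi^*e=\pm N^d\,r(e).
\end{equation}

\section{Eisenstein cohomology}
In this section we define the Eisenstein classes and their denominator. We also collect what we need about the Hecke eigenvalues and Fourier coefficients of the Eisenstein series.

\subsection{The Eisenstein series}
Let
$$E(Z)=\sum_{(C,D)}\det(CZ+D)^{-k}\in M_k(\Gamma),$$
where $(C,D)$ runs over the coprime symmetric pairs modulo ${\rm GL}_g(\Z)$. It has constant term $1$, and
$$T(\ell)E=\lambda_\ell E\qquad\text{with}\qquad\lambda_\ell=\prod_{i=1}^g(1+\ell^{k-i})$$
(see \cite{Fr}, IV.4). The following characterization is due to Elstrodt \cite{El}. We include the short proof.

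\begin{lem}\label{unique}
Let $F\in M_k(\Gamma)$ have constant term $c$. If $T(\ell)F=\lambda_\ell F$ for one prime $\ell$, then $F=cE$.
\end{lem}

\begin{proof}
Suppose that $F-cE\neq0$. Its constant term vanishes, so some power of Siegel's operator $\Phi$ takes it to a nonzero cusp form $G$ of genus $n$, where $1\leq n\leq g$. On forms of genus $j$ one has $\Phi\, T(\ell)=(1+\ell^{k-j})\,T(\ell)\,\Phi$ (\cite{Fr}, IV.4). Writing $h(t)=\ell^{t/2}+\ell^{-t/2}$, we see that $G$ has eigenvalue
$$\prod_{i=1}^n(1+\ell^{k-i})=\ell^{nk/2-n(n+1)/4}\prod_{i=1}^nh(k-i).$$
On the other hand, evaluate $T(\ell)G$ at a point where $\det({\rm Im}\,Z)^{k/2}|G(Z)|$ is maximal. This bounds the eigenvalue by
$$\ell^{nk/2-n(n+1)/2}\prod_{i=1}^n(1+\ell^i)=\ell^{nk/2-n(n+1)/4}\prod_{i=1}^nh(n+1-i).$$
As $k-i>n+1-i>0$, we have a contradiction.
\end{proof}

\subsection{Eisenstein classes and their denominator}
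Put
$$\cE=\{e\in H^w(J,\Q):T(\ell)e=\lambda_\ell e\text{ for all }\ell\},$$
and let $\cE_\Z$ be the intersection of $\cE$ with the image of $H^w(J,\Z)$. The $\lambda_\ell$ are rational, so $\cE\otimes\C$ is the corresponding eigenspace in $H^w(J,\C)$. It contains $[\Omega_E]$, whose constant term is $1$. Hence $r(\cE_\Z)$ is a nonzero ideal of $\Z$.

\begin{defn}\label{denom}
The \emph{denominator} $\delta$ is the positive generator of $r(\cE_\Z)$.
\end{defn}

Thus every class in $\cE$ with constant term $1$ has a denominator divisible by $\delta$, and some such class has denominator exactly $\delta$. With this definition we do not need to know that $\cE$ is one-dimensional.

\begin{rem}
For $p>g+1$ the $p$-part of $\delta$ can equally be computed in $H^d(\Gamma,V)$ with $V=(\bigwedge^g\Z^{2g})^{\otimes s}$, which is the form in which Harder states his problem. Indeed, let $c$ be a primitive root modulo $p$. Multiplying one column of $z$ by $c$ gives an operator which commutes with the $T(\ell)$ and multiplies $r$ by $c^g$. It acts by $c^j$ on the $H^j$ of the corresponding factor of the fibre, and for $0\leq j\leq 2g$ we have $c^j\equiv c^g \bmod p$ only if $j=g$. By the Hochschild--Serre spectral sequence, the direct summand of $H^w(J,\Z_p)$ on which all $s$ operators have residual eigenvalue $c^g$ is $H^d(\Gamma,V\otimes\Z_p)$. The map $r$ factors through this summand.
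\end{rem}

\subsection{Fourier coefficients}\label{fourier}
Write $E=\sum_Ta(T)\,\mathbf e({\rm tr}\,TZ)$, where $T$ runs over the positive semidefinite half-integral matrices. The $a(T)$ are rational numbers with bounded denominators \cite{Si}. We denote their least common denominator by $\dF$. For $1\leq n\leq g$ put
$$\cZ_n=\zeta(1-k)\prod_{i=1}^{\lfloor n/2\rfloor}\zeta(1-2k+2i).$$

An index of rank $n$ is equivalent under ${\rm GL}_g(\Z)$ to a positive definite $n\times n$ matrix $T$ bordered by zeros, and we write $a(T)$ for its coefficient. If $n$ is odd put $\mathfrak f_T=\det(2T)/2$ and $L_T=1$. If $n=2m$, write $(-1)^m\det(2T)=\Delta\mathfrak f_T^2$ with $\Delta$ a fundamental discriminant (possibly $1$), and put $L_T=L(1-k+m,\chi_\Delta)$. In both cases $\mathfrak f_T$ is a positive integer. We use the classical formula for $a(T)$ in the following form (see \cite{Bo} and \cite{Ka}).

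\begin{prop}\label{formula}
There are polynomials $f_\ell(T,X)\in\Z[X]$ with constant term $1$, equal to $1$ if $\ell\nmid\mathfrak f_T$, such that
$$a(T)=\pm\,2^{\lfloor(n+1)/2\rfloor}\,\frac{L_T}{\cZ_n}\,\prod_\ell f_\ell(T,\ell^{k-n-1}).$$
\hfill\qedsymbol
\end{prop}

\begin{lem}\label{goodT}
Let $p$ be a prime and $1\leq n\leq g$. If $n=2m$, fix also a fundamental discriminant $\Delta$ with $(-1)^m\Delta>0$. Then there is a positive definite $T$ of size $n$, belonging to $\Delta$ if $n$ is even, such that $\prod_\ell f_\ell(T,\ell^{k-n-1})$ is a $p$-adic unit.
\end{lem}

\begin{proof}
If $n=2m+1$, let $Q$ be the sum of $m$ hyperbolic planes and $(-1)^mx^2$. If $n=2m$, let $Q$ be the sum of $m-1$ hyperbolic planes and the principal binary form of discriminant $\Delta$. In both cases $Q$ has positive determinant and $\mathfrak f_Q=1$. For $n\leq2$ it is positive definite, and we take $T=Q$.

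For $n\geq3$ there is a positive definite rational quadratic space with the same determinant as $Q$ and the same Hasse invariants at all primes $\ell\neq p$. Indeed, the invariant at $p$ may be chosen to satisfy the product formula (\cite{Se}, IV.3.3). In this space choose a lattice which is isometric to $Q$ over $\Z_\ell$ for all $\ell\neq p$ and is integral at $p$. For its matrix $T$ the number $\mathfrak f_T$ is a power of $p$. The product is then $f_p(T,p^{k-n-1})$, which is congruent to $1$ modulo $p$ because $k>n+1$.
\end{proof}

\section{The logarithmic derivative of a cohomology class}\label{sdlog}
In this section we attach an integral differential form to an integral \'etale cohomology class. Nothing here is special to Siegel modular varieties.

Let $p$ be any prime. Let $\cO$ be the ring of integers of a finite extension $K\subset\C_p$ of $W(\overline\F_p)[1/p]$, with uniformizer $\varpi$. Let $\cX$ be a smooth $\cO$-scheme of relative dimension $w$, and $\cD$ a relative normal crossings divisor, possibly empty. We put
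$$\cU=\cX\setminus\cD,\qquad U=\cU_K,\qquad\omega=\Omega^w_{\cX/\cO}(\log\cD).$$

\subsection{Symbols}
Units $a_1,\dots,a_q$ on $U$ define a \emph{symbol} $\{a_1,\dots,a_q\}\in H^q(U,\Z/p^n(q))$, the cup product of their Kummer classes. We need two results of Bloch and Kato.

\begin{thm}[\cite{BK}, Theorems 1.4 and 5.12]\label{BK}
\emph{(a)} If $A$ is the strict henselization of a smooth $\cO$-scheme at a point of the special fibre, then $H^q(A[1/p],\Z/p^n(q))$ is generated by symbols.

\emph{(b)} If $L$ is a henselian discretely valued field of characteristic $0$ and residue characteristic $p$, then the symbol map $K^M_q(L)/p^n\to H^q(L,\Z/p^n(q))$ is bijective. \hfill\qedsymbol
\end{thm}

Part (a) extends to the complement of $\cD$. This is known in much greater generality (see \cite{SS}), but our case is a short induction.

\begin{lem}\label{local}
Let $e\in H^q(U,\Z/p^n(q))$. Every point of the special fibre of $\cX$ has an \'etale neighbourhood over which $e$ becomes a sum of symbols.
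\end{lem}

\begin{proof}
Let $A$ be the strict henselization at the point, and let $x_1,\dots,x_j$ be equations for the branches of $\cD$ through it. It suffices to show that $H^q(B,\Z/p^n(q))$ is generated by symbols for $B=A[1/px_1\cdots x_j]$. We use induction on $j$, for all smooth $\cO$-schemes and all $q$ at once. The case $j=0$ is Theorem \ref{BK}(a), and the case $q=0$ is trivial.

Put $B'=A[1/px_1\cdots x_{j-1}]$ and consider the Gysin sequence
$$H^q(B',\Z/p^n(q))\to H^q(B,\Z/p^n(q))\xrightarrow{\ \partial\ }H^{q-1}(B'/x_j,\Z/p^n(q-1)).$$
By induction both outer groups are generated by symbols. The ring $A/x_j$ is factorial, so the units of $B'/x_j$ are generated by $\varpi,x_1,\dots,x_{j-1}$ and $(A/x_j)^\times$. They therefore lift to units of $B'$. Since $\partial\{x_j,a_2,\dots,a_q\}=\pm\{\bar a_2,\dots,\bar a_q\}$ for units $a_i$ of $B'$, the middle group is generated by symbols too.
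\end{proof}

\'Etale locally along the special fibre, a unit $a$ on $U$ has the form
\begin{equation}\label{unit}
a=\varpi^{m_0}x_1^{m_1}\cdots x_j^{m_j}\,b,
\end{equation}
with $b$ a unit on $\cX$. Our differentials are relative to $\cO$, so $d\varpi=0$. Thus $da/a$ is a section of $\Omega^1_{\cX/\cO}(\log\cD)$ on all of $\cX$.

\begin{lem}\label{indep}
If $\sum_i\{a_{i1},\dots,a_{iw}\}=0$ in $H^w(U,\Z/p^n(w))$, then
$$\eta=\sum_i\frac{da_{i1}}{a_{i1}}\wedge\dots\wedge\frac{da_{iw}}{a_{iw}}$$
lies in $p^nH^0(\cX,\omega)$.
\end{lem}

\begin{proof}
Let $S$ be the henselization of the local ring of $\cX$ at a generic point of the special fibre. It is a discrete valuation ring with uniformizer $\varpi$. Let $L$ be its fraction field. The logarithmic derivative kills the Steinberg relations, so it defines a homomorphism $K^M_w(L)\to\Omega^w_{L/K}$. Since $L^\times=\varpi^\Z S^\times$, its image lies in $\Omega^w_{S/\cO}=\omega\otimes S$.

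By Theorem \ref{BK}(b) our sum of symbols is divisible by $p^n$ in $K^M_w(L)$. Hence $p^{-n}\eta$ has no pole along any component of the special fibre. As $\cX$ is normal and $\omega$ is invertible, $p^{-n}\eta$ is a global section.
\end{proof}

\subsection{Construction of the form}
Let $e\in H^w(U,\Z/p^n(w))$. Using Lemma \ref{local}, write $e$ locally as a sum of symbols, and take the corresponding sums of logarithmic forms. By Lemma \ref{indep}, applied to the overlaps, their reductions modulo $p^n$ glue and are independent of all choices. We obtain a homomorphism
$$\dlog_n:H^w(U,\Z/p^n(w))\to H^0(\cX\otimes\cO/p^n,\omega).$$
By construction it commutes with \'etale pull-back, with finite extension of $K$, and with reduction from $p^n$ to $p^{n-1}$. It also commutes with the trace along a finite \'etale map of smooth $\cO$-schemes. Indeed, such a map splits \'etale locally on its target, and both traces then become the sum over the sheets.

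From now on assume that $\cX$ is proper and connected. Then $R\Gamma(\cX,\omega)$ is represented, compatibly with base change, by a complex $M^0\to M^1\to\cdots$ of finite free $\cO$-modules. Inverse limits commute with kernels and $\cO_{\C_p}$ is flat over $\cO$, so
$$\varprojlim_nH^0(\cX\otimes\cO_{\C_p}/p^n,\omega)=H^0(\cX,\omega)\otimes_\cO\cO_{\C_p}.$$
Passing to the limit, first over the finite extensions of $K$ and then over $n$, we get
$$\dlog:H^w(U_{\overline K},\Z_p(w))\to H^0(\cX,\omega)\otimes_\cO\cO_{\C_p}.$$

\subsection{Residues and correspondences}
Let $P\in\cX(\cO)$ be a point along which $w$ branches $x_1=0,\dots,x_w=0$ of $\cD$ meet. Composing the Gysin residues along these branches gives a map
$$\res_P:H^w(U_{\overline K},\Z_p(w))\to\Z_p.$$
For a section of $\omega$ let $\Res_P$ be the value at $P$ of its coefficient with respect to $\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_w}{x_w}$. We fix signs so that $\{x_1,\dots,x_w\}$ has residue $1$.

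\begin{prop}\label{principle}
Let $e\in H^w(U_{\overline K},\Z_p(w))$.

\emph{(a)} We have $\Res_P(\dlog e)=\res_P(e)$.

\emph{(b)} Let $u,v:\cU'\to\cU$ be finite \'etale maps over $\cO$. If $u_*v^*e=ce$ with $c\in\Z$, then $u_*v^*\dlog e=c\dlog e$ as forms on $U_{\C_p}$.
\end{prop}

\begin{proof}
(a) It suffices to prove this modulo each $p^n$, and we may enlarge $K$ so that $e$ modulo $p^n$ is defined over $K$. Since $\cO$ is strictly henselian, $P$ lifts to every \'etale neighbourhood of its closed point, and both residues can be computed there. By Lemma \ref{local} we may thus assume that $e=\{a_1,\dots,a_w\}$. Write $a_i$ as in \eqref{unit}, with exponents $m_{i1},\dots,m_{iw}$ at $x_1,\dots,x_w$.

Both residues are multilinear in the $a_i$. Both vanish if some $a_i$ is a unit at the generic point of $P$, and hence also if two of the $a_i$ coincide, because $\{a,a\}=\{a,-1\}$. Both are therefore equal to $\det(m_{ij})$.

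(b) Put $\eta=u_*v^*\dlog e-c\dlog e$. This is a section of $\omega$ on $\cU\otimes\cO_{\C_p}$. By the compatibilities of $\dlog_n$, applied to $\cU$ and $\cU'$, it vanishes modulo every $p^n$.

Choose an affine open ${\rm Spec}\,B\subset\cU$ which meets the special fibre and trivializes $\omega$. Write $\eta=\sum b_i\otimes c_i\in B\otimes\cO_{\C_p}$, with the $b_i$ linearly independent over $\cO$. For every $\cO$-linear map $\phi:\cO_{\C_p}\to\cO$ the element $\sum\phi(c_i)b_i$ lies in $\bigcap_np^nB$. This intersection is zero by Krull's theorem. The maps $\phi$ separate the points of $\cO_{\C_p}$, which is the completion of a free $\cO$-module. So all $c_i$ vanish. Thus $\eta$ is zero on a dense open set, and hence everywhere.
\end{proof}

\section{Bounding the denominator}
We now apply Section \ref{sdlog} to the Kuga variety. We first prove the divisibility at all primes, then the equality at large primes, and finally express the result through zeta values.

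Given $p$ and an integer $N\geq3$ prime to $p$, we take $\cO=W(\overline\F_p)$. Our isomorphism $\C\cong\C_p$ maps $R$ into $\cO$. We let $(\cX,\cD,P)$ be the base change to $\cO$ of the data in Proposition \ref{compact}, so that $\cU=\cW_\cO$. The comparison of Betti and \'etale cohomology, and the roots of unity $\mathbf e(1/p^n)$, identify $H^w(W_N,\Z_p)$ with $H^w(U_{\overline K},\Z_p(w))$. Under this identification $\res_P$ is integration over a small torus around $P$. By \eqref{torus} we therefore have
\begin{equation}\label{resconst}
\res_P(\pi^*e)=\pm N^dr(e)\qquad\text{for }e\in H^w(J,\Z_p).
\end{equation}

\subsection{The lower bound}

\begin{thm}\label{lower}
For all $g\geq2$ and all even $k>g+1$, the integer $\dF$ divides $\delta$.
\end{thm}

\begin{proof}
Fix a prime $p$, an integer $N\geq3$ prime to $p$, and a prime $\ell\neq p$. Choose $e\in H^w(J,\Z)$ whose rational class lies in $\cE$ and which has $r(e)=\delta$. By Proposition \ref{compact},
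$$\dlog(\pi^*e)=F\,\frac{dx}{x}$$
for some $F\in M_k(\Gamma(N))$ with Fourier coefficients in $\cO_{\C_p}$. By Proposition \ref{principle}(a) and \eqref{resconst}, the constant term of $F$ is $\pm N^d\delta$.

The class $T(\ell)e-\lambda_\ell e$ is torsion. So some nonzero multiple of $\pi^*e$ is an eigenvector of $t_\ell$ with eigenvalue $\nu\lambda_\ell$. Applying \eqref{corr} and Proposition \ref{principle}(b) to this multiple gives
$$\pi^*\,T(\ell)\,\pi_*\Omega_F=\nu\lambda_\ell\,\Omega_F.$$
The left side is $J$-invariant, so $F$ has level one. The equation then reads $T(\ell)F=\lambda_\ell F$. By Lemma \ref{unique} we conclude that $F=\pm N^d\delta E$. Thus $\delta E$ has $p$-integral Fourier coefficients. As $p$ was arbitrary, $\dF$ divides $\delta$.
\end{proof}

\subsection{Equality at large primes}
For $w\leq p-2$, the theory of Fontaine and Laffaille \cite{FL} gives an exact equivalence between Galois-stable lattices in crystalline representations with Hodge filtration in the range $[0,w]$ and strongly divisible lattices in the same range. It takes $\Z_p(-w)$ to $\cO$, placed in filtration degree $w$. We use the comparison theorem of Faltings in the following form.

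\begin{thm}[\cite{Fa}, \S\S IV--V, in particular Theorem 5.3]\label{faltings}
Let $\cX$ be smooth and projective over $\cO=W(\overline\F_p)$, let $\cD$ be a relative normal crossings divisor, and let $w\leq p-2$. Then $H^w(U_{\overline K},\Q_p)$ is crystalline, and its filtered Frobenius module is naturally isomorphic to $H^w_{\rm dR}(U/K)$. The image $\Lambda$ of $H^w(U_{\overline K},\Z_p)$ corresponds to the image $M$ of $H^w(\cX,\Omega^\bullet_{\cX/\cO}(\log\cD))$. \hfill\qedsymbol
\end{thm}

We need two standard compatibilities of the rational isomorphism. It commutes with pull-back and trace along finite \'etale maps of $K$-varieties. It also commutes with the residue map at $P$, which is Poincar\'e dual to the boundary map $H^0(P)\to H^w_c(U)$. For the naturality of the period map of open varieties, and its agreement with the one defined by means of the boundary strata, see \cite{Ni}.

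\begin{thm}\label{upper}
If $p>w+1$, then $\ord_p\delta=\ord_p\dF$.
\end{thm}

\begin{proof}
Take for $N$ an odd prime which is a primitive root modulo $p$. We have $p-1>w>2g$, so $p$ does not divide $\nu=N^{g^2}\prod_{i=1}^g(N^{2i}-1)$.

Let $\Lambda_0\subset\Lambda$ and $M_0\subset M$ be the sublattices killed by $t_\ell-\nu\lambda_\ell$ for all $\ell$. By \eqref{corr} all the $t_\ell$, including $t_p$, are given by finite \'etale correspondences over $K$. Hence $\Lambda_0$ is Galois stable, and $\Lambda_0[1/p]$ corresponds to $M_0[1/p]$. Both sublattices are saturated, so $\Lambda_0$ corresponds to $M_0$.

Every $x\in\Lambda_0$ lies in the image of $\pi^*$ rationally, and so $x=\nu^{-1}\pi^*\pi_*x$. Since $p\nmid\nu$ this shows that $\Lambda_0=\pi^*(\cE_\Z\otimes\Z_p)$. By \eqref{resconst}, the residue at $P$ maps $\Lambda_0$ onto $\delta\,\Z_p(-w)$. By exactness of the equivalence, the de Rham residue maps $M_0$ onto $\delta\,\cO$.

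By Proposition \ref{compact}(c), the form $\dF E\,\frac{dx}{x}$ is a section of $\omega$ on $\cX$. Its de Rham class lies in $M_0$ and has residue $\dF$. Thus $\ord_p\delta\leq\ord_p\dF$. Theorem \ref{lower} gives the other inequality.
\end{proof}

\subsection{The denominator in terms of zeta values}

\begin{thm}\label{explicit}
Let $g\geq2$ and let $k>g+1$ be even.

\emph{(a)} If $g$ is odd, then the numerator of $\cZ_g$ divides $\delta$, and
$$\ord_p\delta=\ord_p\cZ_g\qquad\text{for all }p>w+1.$$

\emph{(b)} If $g=2m$, then the numerator of $\cZ_{g-1}$ divides $\delta$. For an odd prime $p$ put
$$\beta_p=\min_\Delta\,\ord_pL(1-k+m,\chi_\Delta),$$
where $\Delta$ runs over the fundamental discriminants with $(-1)^m\Delta>0$. Then
$$\ord_p\delta\geq\max\{\ord_p\cZ_{g-1},\ \ord_p\cZ_g-\beta_p\},$$
with equality for $p>w+1$.
\end{thm}

\begin{proof}
By Theorems \ref{lower} and \ref{upper} it suffices to prove the statements with $\dF$ in place of $\delta$.

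The numerator of each $\cZ_n$ is odd by the theorem of Clausen and von Staudt, so let $p$ be odd. Proposition \ref{formula} and Lemma \ref{goodT} show that the least valuation of a Fourier coefficient of rank $n$ is
$$\begin{cases}-\ord_p\cZ_n&\text{if $n$ is odd,}\\ -\ord_p\cZ_n+\min_\Delta\ord_pL(1-k+n/2,\chi_\Delta)&\text{if $n$ is even,}\end{cases}$$
where $(-1)^{n/2}\Delta>0$. The minimum exists because the coefficients have bounded denominators. Taking $n=g$, and also $n=g-1$ if $g$ is even, we obtain the lower bounds.

Now let $p>w+1$. We must show that the remaining ranks, including rank $0$, give no larger denominator. If $g=2$ only rank $0$ remains, and $\ord_p\cZ_1\geq0$ because $p-1>k$.

If $g\geq3$, then $k\geq 6$ and $p-1>w\geq3k-6\geq2k-2$. Recall that $\zeta(1-j)$ is $p$-integral unless $p-1$ divides $j$, and that $L(1-j,\chi_\Delta)$ is $p$-integral unless $p-1$ divides $2j$. So all zeta values and $L$-values above are $p$-integral. It follows that $0\leq\ord_p\cZ_1\leq\dots\leq\ord_p\cZ_g$, and that the coefficients of rank $n$ have valuation at least $-\ord_p\cZ_n$. This proves both equalities.
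\end{proof}

\begin{rem}
For $k=12$ we have
$$\zeta(-11)=\frac{691}{32760},\qquad\zeta(-21)=-\frac{131\cdot593}{276},\qquad L(-10,\chi_{-3})=-\frac{2\cdot1847}{3}.$$
Here $w=21$ for $g=2$ and $w=30$ for $g=3$. Theorem \ref{explicit} then gives the example stated in the introduction.
\end{rem}

\end{document}
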